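\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{summary}{Summary of the contents}

\title[Almost linear regularity]{An almost linear regularity lemma for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

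\begin{document}

\begin{abstract}
We show that any $r$ forms of degree at most $d$, over a finite field of characteristic exceeding $d$, lie in an ideal generated by $r^{1+o(1)}$ jointly equidistributed forms. Over an algebraically closed field of such characteristic, they lie in a prime complete intersection ideal of the same size.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Polynomials of large rank behave like independent random variables. For this reason, many arguments in number theory, additive combinatorics and commutative algebra begin by replacing a given family of polynomials with a family of large rank. This step is called {\em regularisation}, and it is often the most expensive part of the argument. We shall prove that its cost is almost linear in the number of polynomials, provided that the characteristic exceeds their degrees.

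Let us say that $g_1,\dots,g_s\in\FF_q[x_1,\dots,x_n]$ are {\em $t$-uniform} if
$$
\left|q^{s-n}\,\#\{x\in\FF_q^n: g_i(x)=c_i \text{ for } 1\leq i\leq s\}-1\right|\leq q^{-t}
$$
for every $c\in\FF_q^s$. Given $r$ forms of degree at most $d$, we ask how many $t$-uniform forms are needed to generate an ideal containing them.

Regularisation goes back to Schmidt \cite{S}. Over finite fields it was developed by Green and Tao \cite{GT} and by Kaufman and Lovett \cite{KL}, and it lies behind the proof of Stillman's conjecture by Ananyan and Hochster \cite{AH}. These arguments give bounds that are independent of $n$, but which grow extremely quickly with $r$. Their analytic input is an inverse theorem, asserting that a biased multilinear form has small partition rank. Polynomial bounds for this theorem were found by Mili\'cevi\'c \cite{Mi} and Janzer \cite{J}, a quasi-linear bound by Moshkovitz and Zhu \cite{MZ}, and a linear bound in a recent preprint of Chen and Ye \cite{CY}.

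A good inverse theorem does not by itself make regularisation efficient. The first polynomial bound is due to Lampert and Ziegler \cite{LZ}, who measure the rank of each form relative to the forms of lower degree. In characteristic exceeding $d$, they show that $A(r+t)^B$ forms suffice, with $A$ and $B$ depending only on $d$. Lampert \cite{La} obtained a bound of the same shape for regular sequences that satisfy Serre's condition $R_t$. In both papers a form of low rank is exchanged for as many as $r$ or more new forms. Thus the method produces about $r^2$ forms even for quadrics, and the exponent grows with $d$.

Our main result gives the optimal exponent of $r$ in every degree. Forms are understood to have positive degree.

\begin{theorem}\label{t:main}
Let $d\geq 2$ and $r,t\geq 1$ be integers and let $\ve>0$. Let $f_1,\dots,f_r$ be forms of degree at most $d$ over a finite field of characteristic exceeding $d$. Then there exist $t$-uniform forms $g_1,\dots,g_s$ of degree at most $d$ such that $f_1,\dots,f_r\in(g_1,\dots,g_s)$ and
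\begin{equation}\label{eq:s}
s\ll_{d,\ve}\left(r\,t^{\lfloor\log_2 d\rfloor}\right)^{1+\ve}.
\end{equation}
\end{theorem}

The implied constant is independent of the field and of the number of variables. The example of $r$ independent linear forms shows that one cannot do better than $s=r$. The same proof gives a partition of the whole space.

\begin{theorem}\label{t:part}
Let $d,r,t,\ve$ be as above and suppose that $\FF_q$ has characteristic exceeding $d$. Let $f_1,\dots,f_r\in\FF_q[x_1,\dots,x_n]$ be any polynomials of degree at most $d$. Then $\FF_q^n$ can be partitioned into sets on which $f_1,\dots,f_r$ are all constant, in such a way that each set is the zero locus of a $t$-uniform family of $s$ polynomials of degree at most $d$, for some $s$ satisfying \eqref{eq:s}.
\end{theorem}

Since our estimates are uniform in $q$, they also have geometric content. The following result sharpens the theorem of Lampert \cite{La} in the stated characteristics.

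\begin{theorem}\label{t:ideal}
Let $d,r,t,\ve$ be as above and let $\KK$ be an algebraically closed field of characteristic $0$ or greater than $d$. Then any $r$ forms of degree at most $d$ over $\KK$ lie in a prime ideal generated by a regular sequence of forms $g_1,\dots,g_s$ of degree at most $d$, where $s$ satisfies \eqref{eq:s} and the variety $g_1=\dots=g_s=0$ is non-singular in codimension $t$.
\end{theorem}

We now explain where the saving comes from. Let $g_1,\dots,g_s$ be forms over a field and let $W$ be a space of formal linear combinations of those of degree $a$. Write $\rho(W)$ for the least number of forms of degree less than $a$ which, together with the $g_i$ of degree less than $a$, generate an ideal containing $W$. We call the family {\em $(L,k)$-stable} if
\begin{equation}\label{eq:hall}
\rho(W)>\max\{L\dim W,\,k\}
\end{equation}
for every $a$ and every $W\neq0$. A condition of this kind holds for the minimised systems of quadratic forms used by Heath-Brown \cite{HB}. Stability is cheap to achieve, since a space $W$ with $\rho(W)\leq L\dim W$ can be removed at a price of $L$ new forms per dimension. The difficulty is to prove that it implies equidistribution when $L=s^{o(1)}$.

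The number of common zeros of $g=(g_1,\dots,g_s)$ is
$$
q^{-s}\sum_{\alpha\in\FF_q^s}\ \sum_{x\in\FF_q^n}\psi(\alpha\cdot g(x)),
$$
where $\psi$ is a non-trivial additive character. If one uses the same bound for every $\alpha\neq 0$, then every combination $\alpha\cdot g$ must have rank of order at least $s$. Under \eqref{eq:hall} there may be many combinations of much smaller rank, and so we must count them. The heart of the paper is Proposition \ref{p:key}. It says that if a set of low rank tensors has slowly growing sumsets, then a large part of the set lies in a single ideal with few generators. Stability rules this out, so that the sumsets must grow quickly. As they live in a space of dimension at most $s$, the original set must be small.

The proof of Proposition \ref{p:key} uses entropy and conditionally independent copies, a device familiar from the work of Zhang and Yeung \cite{ZY}. It halves the rank repeatedly, in the spirit of the sunflower lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}. We also need an inverse theorem relative to a stable system. Here we follow the strategy of Lampert and Ziegler \cite{LZ}, which is to decompose a form modulo auxiliary equations and then remove these equations by comparing independent choices. Their theorem cannot be applied directly, since its hypothesis requires the ranks to exceed the number of equations.

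\begin{summary}
Section \ref{s:prem} sets up the language of multilinear systems. In Section \ref{s:red} we deduce the three theorems from a counting result and formulate the statement that is proved by induction on the degree. Section \ref{s:low} contains the estimate for the number of forms of low rank. The induction is completed in Section \ref{s:proof}, by means of the relative inverse theorem and Weyl differencing.
\end{summary}

\section{Preliminary facts about multilinear forms}\label{s:prem}

In this section the characteristic of $\FF_q$ is arbitrary.

\subsection*{Notation}
Put $[d]=\{1,\dots,d\}$ and let $V_1,\dots,V_d$ be finite-dimensional spaces over $\FF_q$. The indices in $[d]$ are called {\em slots}. For $\emptyset\neq S\subset[d]$, a {\em form of type $S$} is a multilinear map $\prod_{i\in S}V_i\to\FF_q$, and its {\em order} is $|S|$. A {\em system} $U$ is a finite list of forms, each with a designated type. We write $|U|$ for its length and $(U)$ for the ideal that it generates. A form $f\in(U)$ of type $S$ can be written $f=\sum uh_u$, where $u$ runs over the members of $U$ of type $T\subset S$ and the {\em cofactor} $h_u$ has type $S\setminus T$, or is a scalar if $T=S$.

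Let $U_S$ be the space of formal linear combinations of the members of type $S$, in which we may freely change basis. Let $U_{<S}$ consist of the members whose type is a proper subset of $S$. A {\em subsystem} is given by a subspace of each $U_S$, and its {\em codimension} is the sum of the codimensions.

If $W$ is a form of type $S$, or a set of such forms, let $\rho_U(W)$ be the least length of a system $X$, with types properly contained in $S$, such that $W\subset(U,X)$. We put $\rho_U(W)=\infty$ if there is none. Clearly $\rho_U(f+f')\leq\rho_U(f)+\rho_U(f')$. We call $U$ {\em $L$-stable} if
$$
\rho_{U_{<S}}(W)>L\dim W
$$
for every $S$ and every non-zero subspace $W\subset U_S$. The {\em rank} of $U$ is the minimum of $\rho_{U_{<S}}(u)$ over all $S$ and all non-zero $u\in U_S$. Passing to a subsystem preserves $L$-stability and does not decrease the rank.

\subsection*{Positivity}
Let $Y(U)\subset V_1\times\dots\times V_d$ be the zero set of $U$ and put
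$$
\mu(U)=q^{|U|}\frac{|Y(U)|}{|V_1\times\dots\times V_d|},\qquad
b_U(f)=\EE_{x\in Y(U)}\psi(f(x)).
$$
The following facts are standard (compare Lovett \cite{Lo}).

\begin{lemma}\label{l:pos}
Let $f$ have type $S$. Then $b_U(f)\geq0$ and
\begin{equation}\label{eq:mono}
\mu(U\cup\{f\})\geq\mu(U)\left(1+b_U(f)\right).
\end{equation}
In particular, $1\leq\mu(U')\leq\mu(U)$ for any subsystem $U'$ of $U$. If the types of $X$ are properly contained in $S$, then $b_U(f)\geq q^{-|X|}b_{U\cup X}(f)$. Hence $b_U(f)\geq q^{-\rho_U(f)}$.
\end{lemma}

\begin{proof}
Let $i\in S$ and fix all the variables other than $x_i$. The $x_i$ for which $x\in Y(U)$ form a subspace or the empty set, so that the sum of $\psi(f)$ over them is non-negative. Thus $b_U(f)\geq 0$, and \eqref{eq:mono} follows from the identity $\mu(U\cup\{f\})=\mu(U)\sum_{c\in\FF_q}b_U(cf)$. If $g$ does not involve slot $i$, then imposing $g=0$ can only decrease the sum of $\psi(f)$ over $Y(U)$, while it divides $|Y(U)|$ by at most $q$. We apply this to each $g\in X$ in turn.
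\end{proof}

\subsection*{Polarisation}
The {\em blow-up} $U^{[m]}$ is the system on $V_1^m,\dots,V_d^m$ in which each $u\in U$ of type $S$ is replaced by the $m^{|S|}$ forms obtained on choosing one of the $m$ vectors in each slot.

Let $P$ be a list of polynomials $P_i$ on a space $V$, with designated degrees $a_i\in[d]$ such that $\deg P_i\leq a_i$. We define $\mu(P)$ to be $q^{|P|}$ times the density of its zero set. Writing $\Delta_hF(x)=F(x+h)-F(x)$, the {\em polar form} of $P_i$ is the symmetric multilinear form $\Delta_{h_1}\cdots\Delta_{h_{a_i}}P_i$. The {\em polar system} $P^\circ$, on $V_1=\dots=V_d=V$, contains a copy of this form for each $i$ and each type of size $a_i$.

\begin{lemma}\label{l:blow}
Let $U$ be $L$-stable. Then $U^{[m]}$ is $m^{-d}L$-stable. If $U$ is viewed as a list of polynomials on $V_1\oplus\dots\oplus V_d$, then $U^\circ$ is $2^{-d}L$-stable. Neither system has smaller rank than $U$.
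\end{lemma}

\begin{proof}
In both cases the combinations of a given type form a direct sum of spaces $U_S$, with at most $m^d$ or $2^d$ summands. The projection to any summand is induced by setting variables equal to zero, and this sends each member of smaller type to zero or to a member of $U_{<S}$. Thus $\rho$ does not increase under projection. Given $W$, we use the projection with the largest image.
\end{proof}

\subsection*{Saturation}
For a system $U$ we put $K_T=\{u\in U_T:u\in(U_{<T})\}$. A {\em reduction} of $U$ is a subsystem complementary to the spaces $K_T$. By induction on $T$, its members of type contained in $T$ generate the same ideal as those of $U$. We call $U$ {\em $L$-saturated} if one reduction, and hence every reduction, is $L$-stable. Otherwise, for some $T$ and some $s\geq1$, we can increase $\dim K_T$ by at least $s$ by adjoining at most $Ls$ forms with types properly contained in $T$. To {\em saturate} $U$ is to repeat this for as long as possible.

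Given weights $\omega(T)\geq1$, let $\omega(X)$ be the sum of the weights of the types of the members of $X$, and put $\omega(K)=\sum_T\omega(T)\dim K_T$.

\begin{lemma}\label{l:sat}
Let $\lambda\geq4$ and suppose that $\omega(T')\leq\omega(T)/(\lambda L)$ whenever $T'\subsetneq T$. Starting from a system $G$, alternately adjoin arbitrary forms and $L$-saturate. Let $Z$ consist of all the arbitrary forms and $A$ of all the forms added by saturation. Then each saturation terminates and $\omega(A)\leq\omega(K)/\lambda$. If $G$ is $\sum_T\omega(T)$-stable, then
$$
\omega(K)\leq4\omega(Z)\quad\text{and}\quad\omega(A)\leq\omega(Z).
$$
\end{lemma}

\begin{proof}
The spaces $K_T$ only grow. A step of saturation increases $\omega(K)$ by at least $s\omega(T)$ and $\omega(A)$ by at most $s\omega(T)/\lambda$. Hence $\omega(A)\leq\omega(K)/\lambda$, and termination follows from $\omega(K)\leq\omega(G)+\omega(Z)+\omega(A)$. If $G$ is $L'$-stable, then
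\begin{equation}\label{eq:base}
\dim(K_T\cap G_T)\leq(|Z|+|A|)/L'.
\end{equation}
With $L'=\sum_T\omega(T)$ this gives $\omega(K)\leq2\omega(Z)+2\omega(A)\leq2\omega(Z)+\omega(K)/2$.
\end{proof}

\section{Reduction to a counting problem}\label{s:red}

The {\em leading form} of a polynomial of designated degree $a$ is its homogeneous part of degree $a$, which may vanish. All our results follow from the next one.

\begin{theorem}\label{t:count}
There is a function $C=C_d(N)=N^{o(1)}$ with the following property. Let $\FF_q$ have characteristic exceeding $d$ and let $1\leq s,k\leq N$. Suppose that $g_1,\dots,g_s\in\FF_q[x_1,\dots,x_n]$ have degree at most $d$ and that their leading forms are $(C,k)$-stable. Then they are $(k/C)$-uniform, and their Jacobian matrix has rank less than $s$ at no more than $2q^{n-s-k/C}$ of their common zeros.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
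Let $N$ be a large multiple of the right hand side of \eqref{eq:s}. Put $C=C_d(N)\geq1$ and $k=\lceil C(t+1)\rceil$, and give a form of degree $a$ the weight
$$
w(a)=(4C)^ak^{\lfloor\log_2a\rfloor}.
$$
Then $k\leq rw(d)\leq N$. We start from $f_1,\dots,f_r$. If the current family is not $(C,k)$-stable, then in some degree $a$ there is either a space $W\neq0$ with $\rho(W)\leq C\dim W$, or a line $W$ with $\rho(W)\leq k$. In the second case a generator of $W$ is a sum of at most $k$ products, modulo the members of lower degree, and each product has a factor of degree at most $a/2$. In either case, therefore, $W$ lies in the ideal generated by the members of lower degree and by forms $u_1,\dots,u_m$ of total weight at most $\frac14w(a)\dim W$. We change basis, delete a basis of $W$ and adjoin $u_1,\dots,u_m$. The ideal does not shrink and the total weight decreases. We thus reach a $(C,k)$-stable family of at most $N$ forms, to which Theorem \ref{t:count} applies.
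\end{proof}

\begin{proof}[Proof of Theorem \ref{t:part}]
We start from the fibres of $(f_1,\dots,f_r)$, each given by $r$ equations of designated degree $d$. Suppose that the leading forms of the equations of a cell are not $(C,k)$-stable, and choose $W$ and $u_1,\dots,u_m$ as above. On this cell each equation in $W$ takes the shape $\sum u_iv_i+v_0=0$, where $v_0,\dots,v_m$ have degree less than $a$. We split the cell according to the values $c_i$ of the $u_i$. On each piece we adjoin the equations $u_i=c_i$ and replace a basis of $W$ by the corresponding equations $\sum c_iv_i+v_0=0$, of designated degree $a-1$. When $a=1$ these equations are constant, and we discard either them or the empty piece. The total weight of the equations decreases, so that the process ends with the required partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ideal}]
The first argument works over $\KK$ and produces a $(C,k)$-stable family $g_1,\dots,g_s$ with $s\leq N$. We claim that any such family defines an irreducible variety of dimension $n-s$, on which the Jacobian has rank $s$ outside a closed set of dimension at most $n-s-t-1$. For fixed $n$ and fixed degrees this is a first-order statement, so that it suffices to prove it over $\overline\FF_p$ for every $p>d$. There the family is stable over every finite field over which it is defined. Every component has dimension at least $n-s$, and so the claim follows from Theorem \ref{t:count} and the Lang--Weil estimate \cite{LW}. Finally, a generically reduced complete intersection is reduced, whence the ideal is prime.
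\end{proof}

\begin{remark}
One cannot take $C$ to be bounded in Theorem \ref{t:count}. The quadrics $\sum_{i\leq m}x_{a,i}y_{a,i}$, for $1\leq a\leq s$, are $(m-1,m-1)$-stable, but their zero set is too large by the factor $(1+(q-1)q^{-m})^s$. Some condition on the field is also needed, since $\sum_i(x_i^qy_i-x_iy_i^q)$ is non-singular and vanishes at every $\FF_q$-point.
\end{remark}

It remains to prove Theorem \ref{t:count}, for which we may assume that $N$ is large. We call a quantity {\em slow} if it is bounded by a function $N^{o(1)}$ that depends only on $d$, and on $\ve$ where this occurs. The letter $C$ denotes a slow quantity that may change from line to line. {\em Sufficiently stable} means $L$-stable for a suitable slow $L$, and similarly for {\em sufficiently saturated}. This $L$ may be increased after the quantities $C$ have been chosen, without affecting them. All systems will have length at most a fixed power of $N$, and the same is true of the parameters $k$, $\kappa$ and $R$ below. Since slowness is unchanged on replacing $N$ by a fixed power, we shall do so without comment.

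We prove the following statement, in every characteristic, by induction on $j$.

\begin{theorem}\label{t:ind}
Let $1\leq j\leq d$ and $1\leq k\leq N$. Let $|S|=j$ and let $G$ be a sufficiently stable system of at most $N$ forms, with types contained in $S$.
\begin{enumerate}
\item[(A$_j$)] If $G$ is $L$-stable, then at most $q^{Ck/L}$ elements $u\in G_S$ have $\rho_{G_{<S}}(u)\leq k$.
\item[(B$_j$)] Let $f$ have type $S$. If $b_G(f)\geq q^{-k}$, then $\rho_G(f)\leq Ck$. If $b_G(f)\geq1-1/C$, then $f\in(G)$.
\item[(C$_j$)] Let $\cU$ be a space of forms of type $S$, a proportion at least $q^{-k}$ of which satisfy $\rho_G(f)\leq k$. Then $\cU\subset(G,X)$, where $X$ consists of at most $Ck$ forms with types contained in $S$.
\item[(D$_j$)] Let $P$ be a list of at most $N$ polynomials of degree at most $j$. If $P^\circ$ is sufficiently stable and has rank at least $k$, then $|\mu(P)-1|\leq q^{-k/C}$.
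\end{enumerate}
\end{theorem}

When $j=1$, stability means linear independence and all four assertions are linear algebra. {\em For the rest of the paper we assume that $j\geq2$ and that the theorem holds for smaller values of $j$.} We take $S=[j]$ in the theorem and call a type {\em proper} if it is a proper subset of $[j]$. By Lemma \ref{l:blow}, the estimate in (D$_{j-1}$) also holds for multilinear systems of order less than $j$.

\begin{lemma}\label{l:drop}
Let $G$ be $L$-stable of order less than $j$, with $L$ sufficiently large. Then $G$ has a subsystem of rank greater than $R$ and codimension at most $CR/L$. If $G=P^\circ$, then the subsystem may be taken to be the polar system of a list of linear combinations of members of $P$.
\end{lemma}

\begin{proof}
We may assume that $R>L$. By (A$_{|T|}$), at most $q^{CR/L}$ elements of $G_T$ have $\rho_{G_{<T}}(u)\leq R$. The common kernel of $\lfloor CR/L\rfloor+1$ random linear functionals avoids all the non-zero ones with positive probability. For a polar system we make the same choice for all types of the same size.
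\end{proof}

\section{Relations and forms of low rank}\label{s:low}

\subsection{Relations in a stable system}
We first show that a stable system has no unexpected relations.

\begin{lemma}\label{l:syz}
Let $|S|\leq j$ and let $U$ be a sufficiently saturated system of order less than $j$, with types contained in $S$ and with $K_S=0$. Choose bases so that each $K_T$ is spanned by members of $U$, which we call redundant. Let $\sum_{u\in U}uh_u=0$ be a relation of type $S$. If $u$ is not redundant and has type $T\neq S$, then $h_u$ lies in the ideal generated by $U$ and the cofactors of the redundant members whose type properly contains $T$.
\end{lemma}

\begin{proof}
Express each redundant member in terms of non-redundant members of smaller type. This changes $h_u$ by an element of the ideal in question, so that we may assume $U$ to be stable. By (D$_{j-1}$) we have $\mu(U)\leq1+\eta$, where $1/\eta$ is as large a slow quantity as we please.

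Choose $c\in T$ and let $U'$ consist of the members that do not involve slot $c$. At a point of $Y(U')$ in the other slots, the remaining members become linear forms in $x_c$. If $e$ is the dimension of the space of linear relations between them, then the mean of $q^e$ over $Y(U')$ is $\mu(U)/\mu(U')\leq1+\eta$. Thus they are independent outside a proportion $\eta$ of $Y(U')$. Wherever they are independent, the relation forces $h_u=0$.

Let $U''$ consist of the members with type contained in $S\setminus T$, and fix a zero of $U''$ in these slots. By Lemma \ref{l:pos}, a proportion at least $q^{|U''|-|U'|}$ of its extensions lie in $Y(U')$. Since $\mu(U')\leq2\mu(U'')$, it follows that $h_u$ vanishes outside a proportion $2\eta$ of $Y(U'')$. Hence $b_{U''}(h_u)\geq1-4\eta$, and (B$_{|S\setminus T|}$) gives $h_u\in(U)$.
\end{proof}

\begin{corollary}\label{c:syz}
Let $|S|\leq j$ and $k\geq0$. Let $G$ be sufficiently stable of order less than $j$, with types contained in $S$. If $G_S\neq0$, assume that $G$ has rank greater than $Ck$. Suppose that $\sum_{g\in G}gh_g$ has type $S$ and lies in $(X)$, where $X$ consists of at most $k$ forms with types properly contained in $S$. Then all the non-scalar cofactors $h_g$ lie in $(G,X')$, where $X'$ consists of at most $Ck$ such forms.
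\end{corollary}

\begin{proof}
We $L$-saturate $G\cup X$, with $L$ as required by Lemma \ref{l:syz}. On taking $\omega(T)=(4L)^{|T|}$ in Lemma \ref{l:sat}, we find that $|A|+\sum_T\dim K_T\leq Ck$. In particular $K_S=0$. A change of basis does not affect the span of the cofactors of a given type. Thus we may take $X'$ to consist of $X$, $A$ and the cofactors of the redundant members.
\end{proof}

The next result allows us to remove auxiliary equations, provided that we have several independent choices for them.

\begin{lemma}\label{l:remove}
Let $k\geq0$ and let $G,D_1,\dots,D_{2^j}$ be systems with proper types, whose union has a sufficiently stable subsystem of codimension at most $k$. Suppose that $f$ has type $[j]$ and that $\rho_{G\cup D_a}(f)\leq k$ for every $a$. Then $\rho_G(f)\leq Ck$.
\end{lemma}

\begin{proof}
Corollary \ref{c:syz} applies to any subsystem of the union. Indeed, after a change of basis, we can move at most $k$ members into $X$ and put their cofactors into $X'$.

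Subtract the decompositions of $f$ belonging to $D_1$ and $D_2$. The corollary shows that the cofactors of the members of $D_1$ lie in $(G,D_1,D_2,X')$, with $|X'|\leq Ck$. If a member involves slot $1$, then its cofactor does not, and so it lies in the ideal of those generators that avoid slot $1$. Hence $\rho_{G\cup D_1'}(f)\leq Ck$, where $D_1'$ consists of the members of $D_1\cup D_2$ that avoid slot $1$. Treating the other pairs in the same way, we obtain $2^{j-1}$ systems that avoid slot $1$. We repeat the argument with the slots $2,\dots,j$, after which the remaining system is empty.
\end{proof}

\subsection{Sharing out the generators of an ideal}
Suppose that $\ell$ random forms lie in an ideal with $\ell e$ generators. We shall see that a typical one of them needs only about $e$ generators, once we work modulo an ideal that depends only on the earlier forms.

Let $\cA$ be a family of proper types that is closed under passing to non-empty subsets. We call a form {\em cheap} if its type lies in $\cA$ and {\em dear} otherwise. In the rest of this section all systems have proper types.

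\begin{lemma}\label{l:share}
Let $\ell,M\geq1$ be slow, let $\kappa\geq1$, and let $G$ be sufficiently stable in terms of $\ell$ and $M$. Let $\xi_1,\dots,\xi_\ell$ be random variables taking finitely many values, and let $f_i$ be a form of type $[j]$ determined by $\xi_i$. Let $X$ be a random system such that $f_1,\dots,f_\ell\in(G,X)$ and $|X|\leq\ell\kappa$, and whose expected number of dear members is at most $\ell\kappa/M$.

Then there are random systems $B_{i-1}$ and $X_i'$, for $1\leq i\leq\ell$, of length at most $(C\ell M)^{O(1)}\kappa$, such that
\begin{enumerate}
\item $B_{i-1}$ is a function of $\xi_1,\dots,\xi_{i-1}$ and of independent randomness;
\item $f_i\in(G,B_{i-1},X_i')$;
\item the expected total number of dear members of $X_1',\dots,X_\ell'$ is at most $C\ell\kappa/M$.
\end{enumerate}
Here $C$ does not depend on $\ell$ or $M$.
\end{lemma}

\begin{proof}
Let $L$ be the stability required by Lemma \ref{l:remove}, and put $a=2^j$ and $\lambda=2a+4$. Let $\omega(T)=(\lambda L)^{|T|}$ if $T\in\cA$ and $\omega(T)=M(\lambda L)^{|T|}$ otherwise. Then
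$$
\EE\,\omega(X)\leq C\ell\kappa\quad\text{and}\quad\omega(X)\leq C\ell M\kappa.
$$
Let $L_1=(C\ell M)^2$, with $C$ large. We construct $\emptyset=B_0\subset B_1\subset\cdots$ so that $G\cup B_i$ is $L_1$-saturated. We write $G_i$ for a reduction of $G\cup B_i$, and $X_i$ for a system of least weight such that $X\subset(G_i,X_i)$.

Suppose that $B_{i-1}$ has been constructed. Put $X^1=X_{i-1}$. Using fresh randomness, draw $X^2,\dots,X^a$ independently from the conditional distribution of $X^1$, given $\xi_1,\dots,\xi_i$ and $B_{i-1}$. Then $X^1,\dots,X^a$ are conditionally exchangeable and $f_i\in(G_{i-1},X^b)$ for each $b$. We obtain $B_i$ by adjoining $X^2,\dots,X^a$ and saturating. This gives (1), and Lemma \ref{l:sat}, with the weights $(4L_1)^{|T|}$, bounds the length of $B_i$.

Let $\omega(X^b)-\delta_b$ be the least weight of a system which, together with $G_{i-1}$ and the other $a-1$ copies, generates an ideal containing $X^b$. By symmetry,
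\begin{equation}\label{eq:tele}
\EE\,\delta_b=\EE\,\delta_1\leq\EE\,\omega(X_{i-1})-\EE\,\omega(X_i).
\end{equation}
Now $L$-saturate $U=G_{i-1}\cup X^1\cup\dots\cup X^a$, by adjoining a system $A$, and let $K_T$ refer to $U\cup A$. Let $K_T^b$ be the projection of $K_T\cap U_T$ to $X^b_T$. It lies in the ideal generated by $G_{i-1}$, $A$, $X^b_{<T}$ and the other copies. In the definition of $\delta_b$ we may therefore use $A$, together with a subsystem of $X^b$ complementary to the spaces $K_T^b$. This shows that
$$
\sum_T\omega(T)\dim K_T^b\leq\delta_b+\omega(A).
$$
Moreover, \eqref{eq:base} and the choice of $L_1$ give
$$
\sum_T\omega(T)\dim\left(K_T\cap(G_{i-1})_T\right)\leq\kappa+\omega(A).
$$
Hence $\omega(K)\leq\kappa+\sum_b\delta_b+(a+2)\omega(A)$. Since $\omega(A)\leq\omega(K)/\lambda$, we deduce that
\begin{equation}\label{eq:defect}
\omega(K)\leq2\kappa+2\sum_b\delta_b.
\end{equation}

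Let $G'$ consist of the cheap members of a reduction of $U\cup A$ and the dear members of $G_{i-1}$. Let $D_b$ consist of the dear members of $X^b$. Every cheap member of $U$ lies in $(G')$, so that $f_i\in(G',D_b)$ for each $b$. On passing to a complement of $K_T\cap U_T$ in $U_T$ for each $T\notin\cA$, the union of $G'$ and the $D_b$ becomes a subsystem of a reduction of $U\cup A$. Thus it has an $L$-stable subsystem of codimension at most $\omega(K)/M$, and Lemma \ref{l:remove} gives $\rho_{G'}(f_i)\leq C\omega(K)/M$.

We take $X_i'$ to consist of the forms in this decomposition, together with the cheap members of $A$ and of the $X^b$. Then (2) holds, and (3) follows on summing \eqref{eq:tele} and \eqref{eq:defect} over $i$.
\end{proof}

\subsection{Sets with slowly growing sumsets}
We say that a form $f$ of type $[j]$ is {\em $(\cA,\kappa,e)$-decomposable} over $G$ if $f\in(G,X,E)$, where $X$ consists of at most $\kappa$ forms with types in $\cA$ and $|E|\leq e$. The next lemma eliminates one type from $\cA$. It increases $\kappa$ substantially, but the increase in $e$ is independent of the parameters. We write $\ell H$ for the $\ell$-fold sumset of $H$.

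\begin{lemma}\label{l:stage}
Let $S$ be a maximal member of $\cA$ and put $\cA'=\cA\setminus\{S\}$. Let $M\geq2$ be an integer, let $\ell$ be a slow multiple of $2M$, and let $G$ be sufficiently stable in terms of $\ell$. Let $\kappa\geq1$ be an integer and put $e=\kappa/M$. Suppose that $H=-H$ is a non-empty set of forms that are $(\cA,\kappa,e)$-decomposable over $G$.

Then there are a system $B$ with $|B|\leq(C\ell)^{O(1)}\kappa$ and a non-empty set $H'=-H'\subset H$, whose elements are $(\cA',(C\ell)^{O(1)}\kappa,Ce)$-decomposable over $G\cup B$, such that
$$
\log\frac{|H|}{|H'|}\leq\frac{4M^2}{\ell}\log\frac{|\ell H|}{|H|}+2.
$$
Here $C$ does not depend on $\ell$ or $M$.
\end{lemma}

\begin{proof}
In this proof, cheap and dear refer to $\cA'$. For each $f\in H$ we fix a decomposition
$$
f=\sum_{a=1}^\kappa g_a(f)h_a(f)+f^\dagger,\qquad f^\dagger\in(G,X(f),E(f)),
$$
where the $g_a(f)$ have type $S$, the system $X(f)$ consists of at most $\kappa$ cheap forms, and $|E(f)|\leq e$. Let $\cF$ be the space of forms of type $[j]\setminus S$. We identify the formal span of the $g_a(f)$ with $\FF_q^\kappa$ and regard the sum over $a$ as a tensor $\theta(f)\in\FF_q^\kappa\otimes\cF$.

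Let $(f_1,\dots,f_\ell)$ be uniformly distributed among the elements of $H^\ell$ with sum zero, and put $m=\ell-\ell/M$. There are at least $|H|^\ell/|(\ell/2)H|$ such tuples, by the Cauchy--Schwarz inequality. Writing $\HH$ for Shannon entropy, the quantities $\eta_i=\HH(f_i\mid f_1,\dots,f_{i-1})$ are non-increasing, by exchangeability. They are at most $\log|H|$, their sum is the logarithm of the number of tuples, and $\eta_\ell=0$. It follows that
\begin{equation}\label{eq:ent}
\log|H|-\eta_m\leq\frac{M}{\ell}\log\frac{|\ell H|}{|H|}.
\end{equation}

We proceed by analysing the relation $f_1+\dots+f_\ell=0$. Adjoin all the $g_a(f_i)$, $X(f_i)$ and $E(f_i)$ to $G$, and $L$-saturate to obtain a system $U$, with $L$ as required by Lemma \ref{l:syz}. We apply Lemma \ref{l:sat} with the weight $(4L)^{|T|}$ for $T\in\cA$ and $M(4L)^{|T|}$ otherwise. It shows that at most $C\ell\kappa$ forms have been adjoined, that at most $C\ell e$ of them have type outside $\cA$, and that $\sum_{T\notin\cA}\dim K_T\leq C\ell e$. Our decompositions give a relation $\sum_{u\in U}uh_u=0$, in which the forms added by saturation have cofactor zero. Let $X^0$ consist of
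\begin{itemize}
\item the adjoined forms of type other than $S$;
\item the cofactors of the redundant members of type properly containing $S$, for bases chosen as in Lemma \ref{l:syz};
\item the members of the $E(f_i)$ and their cofactors;
\item the forms $h_a(f_i)$ with $i>m$.
\end{itemize}
Then $|X^0|\leq C\ell\kappa$. Since $(\ell-m)\kappa=\ell e$, at most $C\ell e$ members of $X^0$ are dear.

Put $I=\cF\cap(G,X^0)$. Generators of type $S$ cannot contribute to an element of $\cF$. Thus Lemma \ref{l:syz} shows that the tensor $\sum u\otimes h_u$, taken over the members of type $S$, has its image in $K_S\otimes(\cF/I)$. By construction, this image also lies in $(G_S\oplus(\FF_q^\kappa)^m)\otimes(\cF/I)$. For $i\leq m$, let $R_i\subset\FF_q^\kappa$ be the projection of $K_S\cap(G_S\oplus(\FF_q^\kappa)^m)$ to the $i$th copy of $\FF_q^\kappa$. Then
\begin{equation}\label{eq:theta}
\theta(f_i)\in R_i\otimes\cF+\FF_q^\kappa\otimes I.
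\end{equation}
Furthermore, by the definition of $K_S$, the forms represented by $R_i$ lie in the ideal generated by $G$, the cheap members of $X^0$, and the $g_a(f_{i'})$ with $i'\leq m$ and $i'\neq i$.

For each $i\leq m$, use fresh randomness to draw $M$ independent tuples from the conditional distribution of $(f_1,\dots,f_\ell)$ given $f_i$. Let $\xi_i$ consist of $f_i$ and these tuples, and let $\tilde R_i$ be the sum of the $M$ spaces $R_i$ attached to them. Let $\pi_i$ be a projection of $\FF_q^\kappa$ with kernel $\tilde R_i$, chosen as a function of $\xi_i$. When $M+1$ exchangeable subspaces are added one at a time, the expected increments in dimension are non-increasing. Hence
$$
\EE\dim\pi_i(R_i)\leq\kappa/(M+1)\leq e.
$$
Let $f_i'$ be the form represented by $(1-\pi_i)\theta(f_i)$. Then $f_i-f_i'$ is determined by $\xi_i$. By \eqref{eq:theta}, these differences all lie in $(G,X)$, where $X$ consists of $X^0$ and the forms represented by bases of the spaces $\pi_i(R_i)$.

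We apply Lemma \ref{l:share} to the forms $f_i-f_i'$, with $m$ and $C\kappa$ in place of $\ell$ and $\kappa$. Choose $i\leq m$ uniformly at random. By Markov's inequality, $X_i'$ has at most $Ce$ dear members with probability at least $1/2$. Let $B$ consist of $B_{i-1}$ and all the $g_a(f)$, where $f$ runs over the entries in positions $i'\leq m$, $i'\neq i$, of the $M$ tuples drawn for the index $i$. Then $f_i'$ lies in the ideal generated by $G$, $B$ and at most $CM\ell\kappa$ cheap forms. Thus, with probability at least $1/2$, the form $f_i$ belongs to the set $H(B)$ of elements of $H$ that are $(\cA',(C\ell)^{O(1)}\kappa,Ce)$-decomposable over $G\cup B$. If $H'$ is the largest of the sets $H(B)$, we conclude that
\begin{equation}\label{eq:upper}
\HH(f_i\mid B,i)\leq\log2+\tfrac12\log|H|+\tfrac12\log|H'|.
\end{equation}

On the other hand, for fixed $i$, the system $B$ is determined by $M+1$ pieces of data that are conditionally independent given $f_i$. These are $B_{i-1}$ and the relevant entries of each of the $M$ tuples. The first is a randomised function of $f_1,\dots,f_{i-1}$. By exchangeability, each piece therefore has mutual information at most $\HH(f_i)-\eta_m$ with $f_i$. Hence
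$$
\HH(f_i\mid B)\geq\HH(f_i)-(M+1)(\HH(f_i)-\eta_m)\geq\log|H|-(M+1)(\log|H|-\eta_m).
$$
The lemma follows on averaging over $i$ and comparing with \eqref{eq:ent} and \eqref{eq:upper}.
\end{proof}

\begin{proposition}\label{p:key}
Let $0<\ve<1$. There is a slow quantity $C_\ve$ with the following property. Let $G$ be a $C_\ve$-stable system of at most $N$ forms with proper types and let $1\leq k\leq N$. Let $H=-H$ be a non-empty set of forms of type $[j]$, all of which satisfy $\rho_G(f)\leq k$. Then there is a system $B$ of at most $C_\ve k$ forms with proper types such that
$$
\log\frac{|H|}{|H\cap(G,B)|}\leq C_\ve+\frac12\max_{1\leq\ell\leq C_\ve}\ell^{\ve-1}\log\frac{|\ell H|}{|H|}.
$$
\end{proposition}

\begin{proof}
Let $C$ be as in Lemma \ref{l:stage}. We may assume that $C$ and $k$ are integers. A {\em round} consists of $2^j-2$ applications of that lemma, which begin with the family of all proper types and end with the empty family. We start with $\kappa_1=k$ and $M_1=2C^{2^j}$. In the $\nu$th application, $\ell_\nu$ is the least multiple of $2M_\nu$ such that
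$$
\ell_\nu^{\,\ve}\geq16JM_\nu^2,\quad\text{where } J=2^j(1+\log_2N).
$$
This application multiplies $e$ by $C$. It multiplies $\kappa$ by a factor $(C\ell_\nu)^{O(1)}$, which we take to be a multiple of $C$. We then put $M_{\nu+1}=\kappa_{\nu+1}/e_{\nu+1}$. All the $M_\nu$ and $\ell_\nu$ are slow and independent of $k$. At the end of the round we have $e\leq k/2$, so that the surviving forms satisfy $\rho(f)\leq\lfloor k/2\rfloor$ relative to the enlarged system. After at most $1+\log_2N$ rounds, and hence at most $J$ applications, they lie in its ideal.

After each application we saturate the accumulated system and use a reduction of it as the new $G$. We do this with a single slow value of $L$, large enough for all the $\ell_\nu$. By Lemma \ref{l:sat}, the total number of forms adjoined is at most $C_\ve k$.

Let $\Delta$ be the maximum in the statement and let $\Lambda$ be the total decrease in $\log|H|$. For the current set $H^*$ we always have $\log(|\ell H^*|/|H^*|)\leq\log(|\ell H|/|H|)+\Lambda$. Each application therefore contributes at most $(\Delta+\Lambda)/(4J)+2$ to $\Lambda$, whence $\Lambda\leq\Delta/3+3J$.
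\end{proof}

\begin{remark}
Take $G=\emptyset$ and let $H$ be a linear space. Then $H\cap(B)$ has slow codimension in $H$, and we may adjoin decompositions of a basis of a complement. Thus a linear space of tensors of partition rank at most $k$, over any finite field, lies in an ideal generated by $k^{1+o(1)}$ forms of smaller order. For matrices over large fields, a sharp form of this is a theorem of Flanders \cite{Fl}.
\end{remark}

\subsection{Proof of \texorpdfstring{(A$_j$)}{(A)}}
For $k\geq1$ put $Z_k=\{u\in G_{[j]}:\rho_{G_{<[j]}}(u)\leq k\}$ and $z(k)=\log_q|Z_k|$. Then $z(k)\leq N$, and $z(k)=0$ for $k\leq L$. In particular we may assume that $L\leq N$.

Let $L\leq k\leq NL$ and apply Proposition \ref{p:key} to $G_{<[j]}$ and $H=Z_k$. By stability, the span of $H\cap(G_{<[j]},B)$ has dimension at most $C_\ve k/L$. Since $\ell Z_k\subset Z_{\ell k}$, we obtain
$$
z(k)\leq3C_\ve k/L+\tfrac12\max_{1\leq\ell\leq C_\ve}\ell^{\ve-1}z(\ell k).
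$$
Let $\zeta$ be the supremum of $k^{\ve-1}z(k)$ over $k\geq1$. For $k>NL$ this function is at most $(NL)^\ve/L$. Hence $\zeta\leq3C_\ve(NL)^\ve/L+\zeta/2$, and so
$$
z(k)\leq6C_\ve N^{2\ve}k/L.
$$
Assertion (A$_j$) follows on letting $\ve$ tend to zero sufficiently slowly with $N$. \qed

\section{Proof of Theorems \ref{t:ind} and \ref{t:count}}\label{s:proof}

\subsection{The relative inverse theorem}
Let $G$ have proper types, none of which is $\{1\}$. For $z=(z_1,\dots,z_r)\in V_1^r$, let $D(z)$ be the system of all forms $g(z_a,\cdot)$, where $1\leq a\leq r$ and $g\in G$ involves slot $1$.

\begin{lemma}\label{l:generic}
Let $r=O_d(1)$ and let $L_0$ be slow. Suppose that $G$ is sufficiently stable in terms of $L_0$ and has rank at least $R\geq1$. Then, for all but a proportion $q^{-R/C}$ of the $z\in V_1^r$, the system $G\cup D(z)$ is $L_0$-stable and has rank at least $R/C$.
\end{lemma}

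We call such a tuple $z$ {\em regular}.

\begin{proof}
Put $U=G\cup D(z)$ and $m=\lfloor L_0\rfloor+1$, and let $\Phi(z)=\mu(U^{[m]})\geq1$. The mean of $\Phi$ is the value of $\mu$ on a subsystem of $G^{[m+r]}$. By Lemma \ref{l:blow}, (D$_{j-1}$) and Markov's inequality, we have $\Phi(z)\leq1+q^{-R/C}$ outside a proportion $q^{-R/C}$ of the $z$.

Fix such a $z$. Suppose that $W\subset U_T$ satisfies $\rho_{U_{<T}}(W)<m\dim W$. On replacing $W$ by $\rho_{U_{<T}}(W)$ forms of smaller order, we shorten the blow-up without enlarging its zero set. Lemma \ref{l:pos} then gives $\Phi(z)\geq q$, which is false. Thus $U$ is $L_0$-stable. Finally, for any non-zero $u\in U_T$, the same lemma gives
$$
\Phi(z)\geq\mu(U_{<T}\cup\{u\})\geq1+q^{-\rho_{U_{<T}}(u)},
$$
which bounds the rank.
\end{proof}

\begin{proof}[Proof of \textnormal{(B$_j$)} when $G$ has proper types]
We prove the two assertions together, treating the second as the case $k=0$. When $k\geq1$, let $R=C_1k$, where $C_1$ is a slow quantity that is large in terms of all the $C$ below. By Lemmas \ref{l:drop} and \ref{l:pos}, we may pass to a subsystem of codimension at most $k$ and so assume that $G$ has rank at least $R$ and that $b_G(f)\geq q^{-2k}$. When $k=0$, we take $R=C_1$ and assume that $b_G(f)\geq1-1/C_1$. In both cases we may replace $V_1$ by the common kernel of the members of type $\{1\}$ and delete these members, without affecting stability, rank, $b_G$ or $\rho_G$.

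Let $G^-$ consist of the members that avoid slot $1$. For $x\in V_1$ put $\mu_x=\mu(G^-\cup D(x))$ and $b_x=b_{G^-\cup D(x)}(f(x,\cdot))$. Then
$$
\EE_x\mu_xb_x=\mu(G)b_G(f),\qquad\EE_x\mu_x=\mu(G)\leq1+q^{-R/C},\qquad\mu_x\geq1.
$$
Hence $\EE_xb_x\geq b_G(f)-q^{-R/C}$.

For $2\leq c\leq j+1$, let $D_c(x)$ consist of the members of $D(x)$ that avoid the slots $2,\dots,c-1$. We claim that, for a proportion at least $\eta_c$ of the $z\in V_1^{2(c-2)}$, there are a form $f_c\equiv f\bmod(G)$ and a set $H\subset V_1$ of density at least $\eta_c$ such that
\begin{equation}\label{eq:glue}
f_c(x,\cdot)\in\left(G^-,D(z),D_c(x),X_x\right)\quad\text{for all }x\in H.
\end{equation}
Here $X_x$ consists of at most $Ck$ forms with types properly contained in $\{2,\dots,j\}$. When $k\geq1$ we shall have $\eta_c\geq q^{-O_d(k)}$, and when $k=0$ we can make $\eta_c$ as close to $1$ as we please by increasing $C_1$. For $c=2$ the claim follows from our bound for $\EE_xb_x$, on applying (B$_{j-1}$) at regular points $x$.

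Suppose that the claim holds for some $c\leq j$. Write $h_g^x$ for the cofactor of $g(x,\cdot)\in D_c(x)$ in \eqref{eq:glue}. By the Cauchy--Schwarz inequality and Lemma \ref{l:generic}, a proportion at least $\tau=\eta_c^5-q^{-R/C}$ of the tuples $(z,x,y,y')$ are regular, have $z$ as in the claim, and are such that $x$, $y$, $y'$ and $x'=x+y'-y$ all lie in $H$. For such a tuple, insert \eqref{eq:glue} into the identity
$$
f_c(x,\cdot)+f_c(y',\cdot)-f_c(y,\cdot)-f_c(x',\cdot)=0
$$
and expand $g(x',\cdot)$ by linearity. The cofactors of $g(x,\cdot)$ and $g(y,\cdot)$ in the resulting relation are $h_g^x-h_g^{x'}$ and $h_g^{x'}-h_g^y$. By Corollary \ref{c:syz}, there is a system $X'$ with $|X'|\leq Ck$ such that
$$
h_g^x-h_g^y\in\left(G^-,D(z,y,y'),D_c(x),X'\right)
$$
for all $g$. If $g$ involves slot $c$, then its cofactor does not, and we may replace $D_c(x)$ by $D_{c+1}(x)$. We now put
$$
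f_{c+1}=f_c-\sum_g g\,h_g^y,
$$
where the sum is over the $g$ that contribute to $D_c$ and involve slot $c$. This form does not depend on $x$, and it satisfies \eqref{eq:glue} with $c+1$ and $(z,y,y')$ in place of $c$ and $z$. By averaging, the claim holds with $\eta_{c+1}=1-\sqrt{1-\tau}\geq\tau/2$.

The system $D_{j+1}(x)$ is empty. For each regular $z$ given by the claim with $c=j+1$, we apply (C$_{j-1}$) to the space of forms $f_{j+1}(x,\cdot)$ and the system $G^-\cup D(z)$. When $k=0$ we observe instead that $H$ spans $V_1$. In both cases we obtain $\rho_{G\cup D(z)}(f)\leq Ck$. Since $\eta_{j+1}^{2^j}>q^{-R/C}$, there are $2^j$ such tuples whose concatenation is regular. Lemma \ref{l:remove} now gives $\rho_G(f)\leq Ck$.
\end{proof}

We next allow members of type $[j]$. Put $G'=G_{<[j]}$ and $\rho'=\min\{\rho_{G'},N^2\}$. What we have just proved implies that
\begin{equation}\label{eq:bias}
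b_{G'}(f)\leq q^{1-\rho'(f)/C}.
\end{equation}
Suppose that $G$ is $L$-stable, with $L$ slow. By (A$_j$) and subadditivity, at most $q^{Ci/L}$ elements $u\in G_{[j]}$ satisfy $\rho'(f+u)\leq i$. (For $i=N^2$ this is trivial.) Hence, if $C_0\geq1$ is slow and $L$ is sufficiently large, then
\begin{equation}\label{eq:sum}
\sum_{\substack{u\in G_{[j]}\\ \rho'(f+u)\geq i}}q^{-\rho'(f+u)/C_0}\ll C_0\,q^{-i/(2C_0)}.
\end{equation}

\begin{proof}[Proof of \textnormal{(B$_j$)} in general]
By orthogonality and Lemma \ref{l:pos},
$$
b_G(f)=\frac{\sum_{u\in G_{[j]}}b_{G'}(f+u)}{\sum_{u\in G_{[j]}}b_{G'}(u)}\leq\sum_{u\in G_{[j]}}b_{G'}(f+u).
$$
If $b_G(f)\geq q^{-k}$, then \eqref{eq:bias} and \eqref{eq:sum} show that $\rho'(f+u)\leq Ck$ for some $u$, as required. For the second assertion, note that at most one $u$ has $\rho'(f+u)\leq L/2$. The other terms contribute at most $Cq^{1-L/C}$, so that we may apply the previous case to the remaining one.
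\end{proof}

\begin{proof}[Proof of \textnormal{(C$_j$)}]
Let $H$ be the set of $f\in\cU+G_{[j]}$ with $\rho_{G'}(f)\leq k$, and put $\overline\cU=(\cU+G_{[j]})/G_{[j]}$. By hypothesis, $|H|\geq q^{-k}|\overline\cU|$. By (A$_j$), the fibres of the map $\ell H\to\overline\cU$ have at most $q^{\ell k}$ elements for any slow $\ell$. Thus $|\ell H|/|H|\leq q^{2\ell k}$. Proposition \ref{p:key}, with $\ve=1/2$, gives a system $B$ with $|B|\leq Ck$ such that $|H\cap(G',B)|\geq q^{-Ck}|H|$. It follows that $\cU\cap(G,B)$ has codimension at most $Ck$ in $\cU$. We obtain $X$ by adjoining a basis of a complement to $B$.
\end{proof}

\subsection{Weyl differencing}
It remains to pass from multilinear forms to polynomials. We carry the equations of lower degree through each application of the Cauchy--Schwarz inequality, as one does with the majorant in the relative Szemer\'edi theorem \cite{CFZ}.

\begin{lemma}\label{l:weyl}
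Let $Q$ be a list of polynomials of degree less than $j$, such that $Q^\circ$ is sufficiently stable and has rank at least $R\geq1$. Let $\nu$ be $q^{|Q|}$ times the indicator function of its zero set. If $F$ has designated degree $j$ and polar form $\Gamma$, then
$$
\left|\EE_x\nu(x)\psi(F(x))\right|^{2^j}\ll_d b_{Q^\circ_{<[j]}}(\Gamma)+q^{-R/C}.
$$
\end{lemma}

\begin{proof}
For $0\leq m\leq j$, consider the polynomials $\Delta_TQ_i(x)$, where $T\subset[m]$ has size at most $a_i=\deg Q_i$ and $\Delta_T=\prod_{c\in T}\Delta_{h_c}$. Those with $|T|=a_i$ do not depend on $x$. Let $\sigma_m(h)$ be the indicator function of their vanishing and $\tau_m(x,h)$ that of the others, each multiplied by $q$ to the power of the number of equations. Put
$$
I_m=\EE_{x,h}\,\sigma_m(h)\tau_m(x,h)\psi(\Delta_{[m]}F(x)).
$$
We have $\sigma_m(h)\tau_m(x,h)\tau_m(x+h_{m+1},h)=\sigma_{m+1}\tau_{m+1}$. The Cauchy--Schwarz inequality in $h$ therefore gives
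\begin{equation}\label{eq:cs}
|I_m|^2\leq(\EE\,\sigma_m)I_{m+1}.
\end{equation}

Now take $m=j$, and introduce a second copy $x'$ of $x$ in the equations that involve $x$. View $\Delta_TQ_i(x)$ as a polynomial of degree $a_i$ in $(x,x',h_1,\dots,h_j)$. Its polar form is the sum of the polar form of $Q_i$ over all words of length $a_i$, in the letters $x$ and $h_c$ with $c\in T$, that contain every such $h_c$. The word that uses each $h_c$ once and $x$ elsewhere occurs for no other $T$, nor in the copies involving $x'$. Thus the polar system of all these equations is a subsystem of $(Q^\circ)^{[j+2]}$.

Put $w(h)=\EE_x\tau_j(x,h)$. It follows from Lemma \ref{l:blow} and (D$_{j-1}$) that each of $\EE\,\sigma_m$, $\EE\,\sigma_jw$ and $\EE\,\sigma_jw^2$ is $1+O(q^{-R/C})$. Hence $\EE\,\sigma_j(w-1)^2\ll q^{-R/C}$, and so
$$
I_j=\EE_h\,\sigma_j(h)\psi(\Gamma(h))+O(q^{-R/C})\ll b_{Q^\circ_{<[j]}}(\Gamma)+q^{-R/C}.
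$$
The lemma now follows from \eqref{eq:cs}.
\end{proof}

\begin{proof}[Proof of \textnormal{(D$_j$)}]
Suppose that $P^\circ$ is $L$-stable. Its rank exceeds $L$, so that we may assume that $k\geq L$. Let $P'$ consist of the members of degree less than $j$, with normalised indicator function $\nu'$. Then
$$
\mu(P)=\sum_F\EE_x\nu'(x)\psi(F(x)),
$$
where $F$ runs over the formal linear combinations of the members of degree $j$. The term $F=0$ is $\mu(P')$, which is handled by (D$_{j-1}$).

Let $F\neq0$ have polar form $\Gamma$, and put $R=\rho'(\Gamma)\geq k$, where $\rho'$ is taken relative to $P^\circ_{<[j]}$. Lemma \ref{l:drop} provides a list $Q$ of combinations of members of $P'$, of codimension at most $CR/L$, such that $Q^\circ$ has rank greater than $R$. We detect the remaining equations of $P'$ with characters. This produces at most $q^{CR/L}$ sums, whose phases all have the same polar form $\Gamma$. By Lemma \ref{l:weyl} and \eqref{eq:bias},
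$$
\left|\EE_x\nu'(x)\psi(F(x))\right|\ll_d q^{CR/L+1-R/C}.
$$
Since $R\geq L$ and $L$ is large, the left hand side is at most $q^{-R/C_0}$, for a slow $C_0$ that is independent of $L$. We conclude by summing over $F$, using \eqref{eq:sum} with $f=0$.
\end{proof}

This completes the induction and the proof of Theorem \ref{t:ind}.

\begin{proof}[Proof of Theorem \ref{t:count}]
Let $P=(g_1-c_1,\dots,g_s-c_s)$. On the diagonal $h_1=\dots=h_a$, the polar form of a polynomial of degree $a$ becomes $a!$ times its leading form, and a multilinear form of smaller order becomes a form of lower degree. Since $d!\neq0$ in $\FF_q$, the hypothesis implies that $P^\circ$ is $C$-stable and has rank greater than $k$. The first assertion is therefore a case of (D$_d$).

For the second, take $c=0$ and let $\tilde P$ consist of the polynomials $g_i(x)$ and $\nabla g_i(x)\cdot y$. Their polar forms correspond to the word in $x$ alone and to the sum of the words containing $y$ exactly once. Thus $\tilde P^\circ$ is a subsystem of $(P^\circ)^{[2]}$, and (D$_d$) applies to it after an increase in $C$. If the Jacobian has rank $s-e(x)$ at $x$, then
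$$
q^{s-n}\sum_{x:\,P(x)=0}\left(q^{e(x)}-1\right)=\mu(\tilde P)-\mu(P)\leq2q^{-k/C},
$$
which gives the required bound.
\end{proof}

\end{document}
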